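# Complex affine manifolds, nilpotent groups and complete fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the universal covers and the developing maps of all compact complex affine manifolds with virtually nilpotent holonomy. The developing map is always a covering onto the complement of an arrangement of coordinate subspaces, and this arrangement comes from a complete simplicial fan. A finite cover of the manifold is the product of a nilmanifold with a manifold homotopy equivalent to the moment-angle manifold of the fan. As a consequence, we find exactly which simply connected homotopy types of closed manifolds admit a complex affine structure after multiplication by a torus. This gives a negative answer to a question of Bosio and Meersseman on characteristic classes.

## Introduction

Three kinds of objects meet in this paper.

(i) *Complex geometry*: compact complex affine manifolds, that is, compact manifolds with an atlas whose changes of charts are affine automorphisms of $\mathbb C^n$.

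(ii) *Group theory*: finitely generated nilpotent groups.

(iii) *Convex geometry*: complete simplicial fans.

One passage between them is known. A complete fan defines an open set $U\subset\mathbb C^n$, on which a lattice of diagonal matrices acts with compact quotient. This quotient is affine, and it is diffeomorphic to the product of a torus with a closed manifold $Z$, which we call a *generalized link*. For the normal fan of a simple polytope, $Z$ is one of the intersections of quadrics studied by Bosio and Meersseman [B-M]. They showed that these have arbitrary torsion in homology, and deduced the same for affine manifolds. Their paper ends with the following problem, where $T^N$ denotes the real torus of dimension $N$.

**Question.** *For which compact complex manifolds $M$ does $M\times T^{2N}$ carry a complex affine structure when $N$ is large? Does it suffice that the total Stiefel-Whitney and Pontrjagin classes of $M$ be trivial?*

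Our purpose is to travel in the opposite direction, from an affine manifold to a fan.

Here is what was known. Compact affine surfaces are classified [I-K-O], [Kl]. In any dimension, Fried, Goldman and Hirsch proved that a compact affine manifold with nilpotent holonomy and a parallel volume form is complete [F-G-H]. Without the volume form, the real theory is complicated. The developing map need not be a covering of its image, even for a torus [S-T]. Benoist analysed real structures with nilpotent or diagonal holonomy by cutting them into orbits of a nilpotent group, and related them to fans [Be1], [Be2]. On the complex side, Ishida classified compact manifolds with a maximal torus action by means of fans [Is]. That theorem needs a large compact torus of symmetries, which a general nilpotent holonomy group does not provide.

We obtain the following results.

- Let $X$ be a compact complex affine manifold with virtually nilpotent holonomy. Then its developing map is the universal covering of $(\mathbb C^*)^a\times\mathbb C^b\times U$, where $U$ is the open set of a complete fan. Its fundamental group is virtually nilpotent, and a finite cover splits off a nilmanifold (Classification Theorem 6.1).
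- Let $M$ be closed and simply connected. If some $M\times T^N$ is complex affine, then $M$ is homotopy equivalent to a generalized link. It is even diffeomorphic to one, unless its homotopy type has an odd sphere as a factor. Conversely, every generalized link occurs (Product Theorem 7.1). The second half of the Question therefore has a negative answer, already for $\mathbb P^1$.
- Flat complex projective structures with virtually nilpotent holonomy obey a similar description (Theorem 8.3).

By the theorems of Tits and Milnor-Wolf, the hypothesis on the holonomy holds whenever $\pi_1(X)$ has subexponential growth. It cannot be weakened to solvability, as the Inoue surfaces show.

The limits of these results should be stated. We do not settle the Question for manifolds $M$ with a large fundamental group, such as curves of genus at least two. In the presence of a sphere factor, we do not determine the diffeomorphism type of $M$.

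Section 0 collects definitions and examples. In Part I we prove that the developing map becomes injective after taking logarithms of some coordinates. The starting point is an argument of [F-G-H] and [Be1]; the new feature is that a complex hypersurface does not disconnect. In Part II we use Poincaré duality to find the shape of the image and then extract the fan. Part III contains the applications.

## 0. Preliminaries

Manifolds are smooth and connected. A complex affine manifold $X$ of dimension $n$ has a developing map $\mathrm{dev}:\tilde X\to\mathbb C^n$. This is a local biholomorphism, equivariant for the holonomy homomorphism $\pi_1(X)\to \mathrm{Aff}(\mathbb C^n)$. The image $\Gamma$ of this homomorphism is the *holonomy group*. Passing to a finite cover of $X$ changes neither $\tilde X$ nor $\mathrm{dev}$.

A simplicial complex $K$ on $\{1,\dots,n\}$ is assumed to contain all singletons. Its maximal faces are called *facets*. Put
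$$U(K)=\{z\in\mathbb C^n \mid \{i\mid z_i=0\}\in K\}.$$
The complement of $U(K)$ has complex codimension at least $2$, so $U(K)$ is $2$-connected. Every open subset of $\mathbb C^n$ which is invariant under $(\mathbb C^*)^n$ and meets all coordinate hyperplanes has this form. Joins of complexes correspond to products of open sets. A simplex gives $\mathbb C^n$, and its boundary gives $\mathbb C^n\setminus\{0\}$. We allow $n=0$.

A linear subspace $W\subset\mathbb R^n$ acts on $U(K)$ by $w\cdot z=(e^{w_i}z_i)_i$.

**Definition 0.1.** The complex $K$ is *starshaped* if some subspace $W$ acts properly on $U(K)$ with compact quotient. The quotient $Z=U(K)/W$ is then called a *generalized link*.

Let $m=\dim W$. The action is free, and a principal bundle with contractible structure group is trivial. Hence $Z$ is a closed $2$-connected manifold of dimension $2n-m$, and
$$U(K)\cong Z\times\mathbb R^m. \tag{1}$$
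It is known that $K$ is starshaped exactly when it underlies a complete simplicial fan, which then lives in $\mathbb R^{n-m}$. In that case $K$ triangulates $S^{n-m-1}$, and $Z$ is homeomorphic to the moment-angle manifold of $K$. See [Bo], [P-U] and the survey [Pa].

**Example 0.2. Links.** If $K$ is the boundary of the dual of a simple polytope, the corresponding $2$-connected link of [B-M] is a generalized link. If it is cut out in the sphere by $p$ quadrics, then $m=p+1$.

**Example 0.3. Diagonal quotients.** Let $\Lambda$ be a lattice in $W$. Then $U(K)/\Lambda$ is a compact complex affine manifold, diffeomorphic to $Z\times T^m$. We may multiply it by $a$ copies of $\mathbb C^*/2^{\mathbb Z}$ and $b$ copies of $\mathbb C/\mathbb Z[i]$. This gives an affine structure on $Z\times T^{m+2a+2b}$ with developing image $(\mathbb C^*)^a\times\mathbb C^b\times U(K)$. Compare [B-M, Lemma 12.1].

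**Example 0.4. Twisted quotients** (after Blanchard [Bl] and Sommese [So]). View the quaternions as complex $2\times2$ matrices, and fix a lattice of quaternions. On $\mathbb C^2\times(\mathbb C^2\setminus\{0\})$, consider the homothety of ratio $2$ and the maps $(x,y)\mapsto(x+qy,y)$, with $q$ in the lattice. They generate a group $\mathbb Z^5$, and the quotient is diffeomorphic to $S^3\times T^5$. Here the holonomy is abelian but not diagonalizable, and the translations in $x$ depend on $y$.

We need one result from commutative algebra. It combines the theorem of Avramov and Golod with Stanley's description of Gorenstein complexes; see [B-P, Sections 3.4 and 4.5–4.7] and [St, Theorem II.5.1].

**Theorem 0.5.** *Assume that $H^*(U(K),\mathbb Q)$ is a Poincaré duality algebra. Then $K$ is the join of a possibly empty simplex with a rational homology sphere $L$. If $L$ has $n'$ vertices and dimension $d-1$, then:*

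(i) *every facet of $L$ has $d$ vertices, and every face with $d-1$ vertices lies in exactly two facets;*

(ii) *the top nonzero degree of $H^*(U(K),\mathbb Q)$ is $n'+d$.*

# Part I: The developing map

In Parts I and II, $X$ is a compact complex affine manifold of dimension $n$ with virtually nilpotent holonomy.

## 1. Triangular form of the holonomy

Consider a decomposition $\mathbb C^n=V_0\oplus V_1\oplus\dots\oplus V_r$, with a basis of each summand. We call $V_1,\dots,V_r$ the *blocks*. The basis of the block $V_i$ is $e_{i,1},\dots,e_{i,n_i}$, and the corresponding coordinates are $z_{i,j}$.

**Definition 1.1.** The *triangular group* $G$ consists of the maps
$$(v_0,v_1,\dots,v_r)\longmapsto (u_0v_0+t,\ \chi_1u_1v_1,\ \dots,\ \chi_ru_rv_r),$$
where $t\in V_0$, $\chi_i\in\mathbb C^*$, and each $u_i$ is upper triangular with ones on the diagonal.

Thus $G=(\mathbb C^*)^r\times G_u$ with $G_u$ unipotent. It is a connected nilpotent group, and its universal cover is $\tilde G=\mathbb C^r\times G_u$.

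**Lemma 1.2.** *After passing to a finite cover of $X$ and choosing affine coordinates, the holonomy group lies in a triangular group.*

*Proof.* We may assume that the Zariski closure of $\Gamma$ is connected and nilpotent. It is then the direct product of an algebraic torus and a unipotent group [Bor, Theorem 10.6].

The torus fixes a point, which we take as the origin. Let $V_0$ be its fixed subspace and $V_1,\dots,V_r$ its other weight spaces. An element of the unipotent factor commutes with the torus. So it sends the origin into $V_0$, and its linear part preserves each $V_i$. Kolchin's theorem provides the bases. $\square$

The *level* of $v_i\in V_i$ is the largest $j$ with $z_{i,j}\neq0$; the zero vector has level $0$. The orbits of $G$ are obtained by prescribing the levels of $v_1,\dots,v_r$. We call them *cells*. Put $H_i=\{z_{i,n_i}=0\}$. The open cell is
$$O=\mathbb C^n\setminus(H_1\cup\dots\cup H_r)\cong(\mathbb C^*)^r\times\mathbb C^{n-r}.$$

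We say that the affine structure is *reduced* if $\Gamma\subset G$ and the developing image meets every $H_i$.

**Lemma 1.3.** *Assume that $\Gamma\subset G$. Let $I$ be the set of indices $i$ such that the developing image misses $H_i$. Let $E:\mathbb C^n\to\mathbb C^n$ be given on each block $V_i$, $i\in I$, by*
$$(t_1,\dots,t_{n_i-1},w)\longmapsto(e^wt_1,\dots,e^wt_{n_i-1},e^w),$$
*and by the identity on the other summands. Then $\mathrm{dev}=E\circ \mathrm{dev}'$, where $\mathrm{dev}'$ is the developing map of a reduced affine structure on the same complex manifold. For this structure, the blocks $V_i$ with $i\in I$ have become part of $V_0$.*

*Proof.* The map $E$ is a covering of the complement of $\bigcup_{i\in I}H_i$. Since $\tilde X$ is simply connected, $\mathrm{dev}$ lifts to a local biholomorphism $\mathrm{dev}'$.

Fix $i\in I$. A deck transformation multiplies $z_{i,n_i}$ by a constant, so it adds a constant to $w$. It acts on the ratios $t_j=z_{i,j}/z_{i,n_i}$ by an affine map whose linear part is triangular with ones on the diagonal. Hence the new holonomy is triangular for the enlarged $V_0$. The remaining hyperplanes $H_i$ are still met. $\square$

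## 2. Lifting the triangular group

The next statement goes back to [F-G-H] and, in this generality, to Benoist [Be1]. We include a proof.

**Proposition 2.1.** *If $\Gamma\subset G$, then $\tilde G$ acts on $\tilde X$ in such a way that $\mathrm{dev}$ is equivariant.*

*Proof.* Choose a real basis $\xi_1,\dots,\xi_s$ of the Lie algebra $\mathfrak g$ of $G$ such that the spaces $\mathfrak g_k=\langle\xi_1,\dots,\xi_k\rangle$ satisfy $[\mathfrak g,\mathfrak g_k]\subset\mathfrak g_{k-1}$. Let $G_k\subset\tilde G$ be the corresponding connected subgroups, which are simply connected.

Each $\xi\in\mathfrak g$ is a vector field on $\mathbb C^n$. We denote its pull-back to $\tilde X$ by $\tilde\xi$. A deck transformation sends $\tilde\xi_k$ to $\tilde\xi_k$ plus a linear combination of $\tilde\xi_1,\dots,\tilde\xi_{k-1}$.

Assume that the action of $G_{k-1}$ has been lifted. Choose a compactly supported function $\varphi$ on $\tilde X$ whose translates under $\pi_1(X)$ sum to $1$. The sum of the translates of $\varphi\tilde\xi_k$ has the form
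$$\eta=\tilde\xi_k+\sum_{l<k}f_l\,\tilde\xi_l,$$
with smooth functions $f_l$. This field descends to the compact manifold $X$, so it is complete.

Let $x(t)$, $t\in\mathbb R$, be an integral curve of $\eta$. Let $h(t)\in G_k$ be the solution of
$$\dot h\,h^{-1}=\xi_k+\sum_{l<k}f_l(x(t))\,\xi_l,\qquad h(0)=1.$$
It is defined for all $t$, and $\mathrm{dev}(x(t))=h(t)\,\mathrm{dev}(x(0))$. The element $g(t)=\exp(t\xi_k)h(t)^{-1}$ has trivial image in $G_k/G_{k-1}$, so it lies in $G_{k-1}$. The curve $g(t)\cdot x(t)$ is therefore defined, and it develops onto $\exp(t\xi_k)\,\mathrm{dev}(x(0))$. It is thus an integral curve of $\tilde\xi_k$ through $x(0)$, defined for all time.

So $\tilde\xi_k$ is complete. A finite-dimensional Lie algebra spanned by complete vector fields integrates to an action of the simply connected group [Pal]. Hence the action of $G_k$ lifts, and we conclude by induction. $\square$

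**Corollary 2.2.** *For every cell $C$, each component of $\mathrm{dev}^{-1}(C)$ is a covering of $C$. In particular, the developing image is a union of cells.*

*Proof.* The orbits of $\tilde G$ in $\mathrm{dev}^{-1}(C)$ are open, so they are its components. Each of them maps to $C$ by an equivariant local diffeomorphism of homogeneous spaces, which is a covering. $\square$

## 3. The Injectivity Theorem

**Injectivity Theorem 3.1.** *If the affine structure is reduced, then $\mathrm{dev}$ is injective. Its image $\Omega$ is invariant under $G$ and equals $U(K)$ for some simplicial complex $K$ on the set of the $n$ coordinates.*

*Proof.* The set $\mathrm{dev}^{-1}(O)$ is the complement of a complex hypersurface in $\tilde X$. It is therefore dense and connected. By Corollary 2.2, it is a connected covering of $O$.

The group $\pi_1(O)=\mathbb Z^r$ is generated by small loops around the hyperplanes $H_i$. The developing image is open and meets $H_i$, so it contains a point of $H_i$ lying on no other $H_j$. Near that point $\mathrm{dev}$ has a local inverse, so the $i$-th loop lifts to a closed loop. Hence the covering has degree one.

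Suppose that two distinct points of $\tilde X$ have the same image. They have disjoint neighbourhoods with the same open image. That image meets $O$, which is a contradiction. So $\mathrm{dev}$ is injective.

Finally, $\Omega$ is an open union of cells, and each cell is invariant under $(\mathbb C^*)^n$. It meets the hyperplanes $H_i$ by hypothesis, and the other coordinate hyperplanes because it contains $O$. $\square$

**Remark 3.2.** Over $\mathbb R$, the hyperplanes $H_i$ cut the universal cover into pieces, and many pieces may develop onto the same orthant. This is the source of the examples in [S-T] and [Be2].

# Part II: The domain and its fan

In Sections 4 and 5 the structure is reduced. We identify $\tilde X$ with $\Omega=U(K)$ and $\pi_1(X)$ with $\Gamma\subset G$.

## 4. The nilmanifold factor

**Proposition 4.1.** *After passing to a finite cover of $X$, the group $\Gamma$ is a cocompact lattice in a closed connected subgroup $A\subset\tilde G$. This subgroup acts freely and properly on $\Omega$. The quotient $Y=\Omega/A$ is a closed $2$-connected manifold, and*
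$$\Omega\cong A\times Y,\qquad X\cong(\Gamma\backslash A)\times Y.$$

*Proof.* The projection of $\Gamma$ to $(\mathbb C^*)^r$ is finitely generated, so after passing to a subgroup of finite index it is free abelian. Then $\Gamma$ lifts to a subgroup of $\tilde G$. This subgroup is discrete, since it acts properly discontinuously on $\Omega$.

By Malcev's theorem [Ra, Chapter II], a discrete subgroup of a simply connected nilpotent Lie group is a cocompact lattice in a closed connected subgroup $A$. The group $A$ is diffeomorphic to a Euclidean space and has no nontrivial compact subgroup.

Since $\Gamma$ is cocompact in $A$, the action of $A$ on $\Omega$ is proper and cocompact, and hence also free. The principal bundle $\Omega\to Y$ is trivial because $A$ is contractible. $\square$

Put $N=\dim A$. This is the Hirsch length of $\Gamma$.

The space $U(K)$ has the homotopy type of the closed simply connected manifold $Y$, so Theorem 0.5 applies. Write $K=\Delta*L$, where $\Delta$ is a simplex with $c$ vertices. These are the vertices belonging to every facet of $K$, and we call them *free*. Then
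$$\Omega=\mathbb C^c\times U(L).$$
Keep the notation $n'$ and $d$ of Theorem 0.5, and put $m=n'-d$. We have $2n-N=\dim Y=n'+d$ and $n=c+n'$. Therefore
$$N=m+2c. \tag{2}$$

## 5. Construction of the fan

Let $x=(i,j)$ and $y=(i,l)$ be two coordinates of the same block. We write $x<y$ if $j<l$.

**Lemma 5.1.** *Let $x<y$. If $\sigma\in K$ does not contain $y$, then $\sigma\cup\{x\}\in K$. In particular, every facet of $K$ contains $x$ or $y$.*

*Proof.* Take a point of $\Omega$ whose vanishing coordinates are those of $\sigma$. Then $z_y\ne0$. For a suitable $t$, the element $z_x\mapsto z_x+tz_y$ of $G$ makes $z_x$ vanish and changes no other coordinate. $\square$

The coordinates of $V_0$ are free, because $G$ contains the translations of $V_0$.

Next, if $x<y$ and $y$ is free, then $x$ is free. Indeed, for any face $\sigma$, Lemma 5.1 shows that $(\sigma\setminus\{y\})\cup\{x\}$ is a face. We may add the free vertex $y$ to it, so $\sigma\cup\{x\}$ is a face.

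Hence the free coordinates of the block $V_i$ are its first $c_i$ coordinates, for some $c_i\geq0$. Put
$$\bar V_i=V_i/\langle e_{i,1},\dots,e_{i,c_i}\rangle,$$
and denote by $\bar v_i$ the class of $v_i$. Then $U(L)\subset\bigoplus_i\bar V_i$ and $c=\dim V_0+\sum_i c_i$.

**Lemma 5.2.** *There is a nonempty family $\mathcal S$ of $m$-element subsets of $\{1,\dots,r\}$ such that*
$$v\in\Omega\iff \{i\mid\bar v_i\neq0\}\ \text{contains a member of }\mathcal S.$$

*Proof.* A facet $\sigma$ of $L$ omits exactly $m$ vertices of $L$. By Lemma 5.1, these lie in distinct blocks. Let $S(\sigma)$ be the set of these blocks, and let $\mathcal S$ be the family of all the $S(\sigma)$.

Suppose that $\sigma$ omits $y$, and let $x$ be another vertex of $L$ in the same block. Then $x\in\sigma$. By Theorem 0.5(i), the face $\sigma\setminus\{x\}$ lies in a second facet. That facet omits $x$, so it contains $y$. It is therefore $(\sigma\setminus\{x\})\cup\{y\}$.

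Thus the omitted vertex can be moved freely within its block. In other words, the facets of $L$ are exactly the sets obtained by choosing $S\in\mathcal S$ and deleting one arbitrary vertex from each block of $S$. A point lies in $U(L)$ if and only if its vanishing coordinates belong to a common facet. This is the stated condition. $\square$

Let $\mathbb T=(S^1)^r\subset G$ be the compact torus which rotates each block by a scalar. It commutes with $A$. For $S\in\mathcal S$, let $C_S$ be the cell in which $v_i$ has level $c_i+1$ for $i\in S$, and level $0$ for $i\notin S$.

**Lemma 5.3.** *Let $S\in\mathcal S$. Then $A$ acts transitively on $C_S/\mathbb T$, and $c_i=0$ for every $i\notin S$.*

*Proof.* By Lemma 5.2, the cell $C_S$ lies in $\Omega$, and the other points of its closure do not. So $C_S$ is closed in $\Omega$, and $A$ acts properly and cocompactly on $C_S/\mathbb T$.

Put $c_S=\dim V_0+\sum_{i\in S}c_i$. Take as coordinates on $C_S/\mathbb T$ those of $V_0$, together with $\log|z_{i,c_i+1}|$ and the ratios $z_{i,j}/z_{i,c_i+1}$ for $i\in S$ and $j\le c_i$. They identify $C_S/\mathbb T$ with $\mathbb R^m\times\mathbb C^{c_S}$.

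The action of $A$ on this space is proper, hence free. The quotient is a closed contractible manifold, that is, a point. So the action is transitive and $N=m+2c_S$. Comparison with (2) gives $c_S=c$, which is the second assertion. $\square$

Call the block $V_i$ *twisted* if $c_i>0$, and let $J$ be the set of twisted blocks. Example 0.4 has one twisted block. Lemma 5.3 says that $J$ is contained in every member of $\mathcal S$. Consequently
$$U(L)=\prod_{i\in J}(\bar V_i\setminus\{0\})\times U'. \tag{3}$$
Here $U'\subset\bigoplus_{i\notin J}V_i$ is the set of points whose nonzero blocks include $S\setminus J$ for some $S\in\mathcal S$. For $i\in J$ we have $\dim\bar V_i\geq2$, since $U(L)$ meets every coordinate hyperplane.

**Proposition 5.4.** *The complex $L$ is starshaped, for a subspace $W$ of dimension $m$.*

*Proof.* Put
$$P=V_0\times\prod_{i\in J}\{v_i\mid v_i\text{ has level }c_i+1\},\qquad U_0=U'\cap\bigoplus_{i\notin J}\mathbb Ce_{i,1}.$$
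The set $P\times U_0$ is the intersection of $\Omega$ with a $G$-invariant linear subspace. So $A$ acts properly and cocompactly on
$$(P\times U_0)/\mathbb T=(P/\mathbb T)\times U_+,$$
where $U_+=\{(|v_i|)_{i\notin J}\mid v\in U'\}$. The action is a product action. On $U_+$ it is the exponential action through the homomorphism
$$\ell=(\log|\chi_i|)_{i\notin J}:A\longrightarrow\mathbb R^{r-|J|}.$$

Now $P$ is a factor of $C_S$ for any $S\in\mathcal S$. By Lemma 5.3, the group $A$ is transitive on $P/\mathbb T\cong\mathbb R^{|J|+2c}$. Let $A'$ be the stabilizer of a point. It is connected, and it has dimension $m-|J|$ by (2). It acts properly and cocompactly on $U_+$.

The kernel of $\ell$ on $A'$ acts trivially on $U_+$, so it is compact and hence trivial. Therefore $W'=\ell(A')$ is a linear subspace of dimension $m-|J|$, acting properly and cocompactly on $U_+$.

Let $W=\mathbb R^J\times W'$ act on $U(L)$, the element $w$ multiplying $\bar V_i$ by $e^{w_i}$. By (3), the map $\bar v\mapsto(|\bar v_i|)_i$ is a proper equivariant surjection from $U(L)$ onto $(0,\infty)^J\times U_+$. Hence $W$ acts properly and cocompactly on $U(L)$. $\square$

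Let $Z=U(L)/W$ be the resulting generalized link.

**Proposition 5.5.** *If there is no twisted block, then $Y$ is diffeomorphic to $Z$.*

*Proof.* In this case $P=V_0$ and $\Omega=V_0\times U(L)$. Since $A$ is transitive on $V_0$, we have $Y=U(L)/A'$. An element $\alpha$ of the Lie algebra of $A'$ acts on $V_i$ by a matrix
$$\ell_i(\alpha)+\sqrt{-1}\,\theta_i(\alpha)+\nu_i(\alpha),$$
where $\theta_i(\alpha)$ is real and $\nu_i(\alpha)$ is strictly upper triangular.

By (1), there is a smooth map $\mu:U(L)\to W$ with $\mu(w\cdot v)=\mu(v)+w$. After averaging, it is invariant under $\mathbb T$. The fibre $\mu^{-1}(0)$ is a compact submanifold diffeomorphic to $Z$. The derivative of $\mu$ at $v$ along $\alpha$ is
$$\ell(\alpha)+d\mu_v(\nu(\alpha)v).$$

Conjugate $A'$ by the diagonal map $e_{i,j}\mapsto\varepsilon^je_{i,j}$. This map preserves $U(L)$, so the diffeomorphism type of the quotient is unchanged. The conjugation leaves $\ell$ and $\theta$ fixed and makes $\nu$ arbitrarily small. Since $\ell$ is an isomorphism onto $W$, the orbits of $A'$ become transverse to $\mu^{-1}(0)$.

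We obtain a local diffeomorphism $Z\to Y$ of closed manifolds. As $Y$ is simply connected, it is a diffeomorphism. $\square$

## 6. The Classification Theorem

**Classification Theorem 6.1.** *Let $X$ be a compact complex affine manifold with virtually nilpotent holonomy. There exist integers $a,b\geq0$, a starshaped complex $L$, and a generalized link $Z=U(L)/W$, with the following properties. Put $m=\dim W$.*

(i) *In suitable affine coordinates, the developing map is the universal covering of*
$$(\mathbb C^*)^a\times\mathbb C^b\times U(L).$$
*In particular, $\tilde X$ is biholomorphic to $\mathbb C^{a+b}\times U(L)$.*

(ii) *The group $\pi_1(X)$ is virtually nilpotent, of Hirsch length $N=m+2a+2b$.*

(iii) *A finite cover of $X$ is diffeomorphic to the product of an $N$-dimensional nilmanifold with a closed $2$-connected manifold $Y$. Moreover, $Y\times\mathbb R^N$ is diffeomorphic to $Z\times\mathbb R^N$.*

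(iv) *Assume that the holonomy is diagonalizable, or that $L$ does not have the boundary of a simplex as a join factor. Then $Y$ is diffeomorphic to $Z$.*

*Conversely, all such data $(a,b,L,Z)$ occur.*

*Proof.* By Lemmas 1.2 and 1.3, a finite cover of $X$ has a reduced structure with $\mathrm{dev}=E\circ\mathrm{dev}'$. By Theorem 3.1 and Section 4, the map $\mathrm{dev}'$ identifies $\tilde X$ with $\mathbb C^c\times U(L)$. The complex $L$ is starshaped by Proposition 5.4.

The map $E$ involves only coordinates of the new $V_0$, and these are free. This proves (i), with $a=|I|$ and $b=c-a$.

Statements (ii) and (iii) follow from Proposition 4.1 and formulas (1) and (2).

For (iv), it suffices by Proposition 5.5 to show that there is no twisted block. By (3), a twisted block has dimension at least $3$ and gives a join factor of $L$ which is the boundary of a simplex. This is excluded by the second hypothesis. Under the first one, we may start with blocks of dimension one.

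The converse is Example 0.3. $\square$

# Part III: Applications

## 7. Products with tori

**Product Theorem 7.1.** *Let $M$ be a closed manifold.*

(i) *Assume that every finite-dimensional complex representation of $\pi_1(M)$ has virtually nilpotent image. If some $M\times T^N$ is complex affine, then $\pi_1(M)$ is virtually nilpotent, and the universal cover of $M$ has the homotopy type of a generalized link.*

(ii) *If $M$ is simply connected and $M\times T^N$ is complex affine, then $M\times\mathbb R^N\cong Z\times\mathbb R^N$ for a generalized link $Z$. If moreover the homotopy type of $M$ has no factor $S^{2k-1}$ with $k\geq2$, then $M$ is diffeomorphic to $Z$.*

(iii) *If $M$ is a generalized link, then $M\times T^N$ is complex affine for all large $N$ such that $\dim M+N$ is even.*

*Proof.* In (i), the holonomy group is generated by the image of $\pi_1(M)$ and a central subgroup. So it is virtually nilpotent, and Theorem 6.1 applies. This also gives the first assertion of (ii). Statement (iii) is Example 0.3.

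Assume now that $M$ is simply connected and has no sphere factor. Then $L$ does not have the boundary of a simplex as a join factor. Every finite cover of $M\times T^N$ is diffeomorphic to $M\times T^N$. Theorem 6.1(iv) therefore gives a diffeomorphism
$$M\times T^N\cong Z\times T^N.$$
We may assume that $Z$ is not a point. Then $\dim Z\geq5$, since the only generalized link of dimension between $1$ and $4$ is $S^3$.

The circles can now be removed one at a time. After composing with a linear automorphism of $T^N$, the diffeomorphism induces the identity on $\mathbb Z^N$. Lifting it to infinite cyclic covers yields an h-cobordism between $M\times T^{N-1}$ and $Z\times T^{N-1}$. The Whitehead group of a free abelian group vanishes [B-H-S], so these two manifolds are diffeomorphic by the s-cobordism theorem. We conclude by induction on $N$. $\square$

A generalized link attached to a sphere of dimension $d-1$ with $n'$ vertices has dimension $n'+d$. So there is none in dimension $2$ or $4$. In dimension $6$, the complex is a square and the link is $S^3\times S^3$. In dimension $8$, the complex is a hexagon or a triangular bipyramid. The first gives $b_3=9$, and the second gives $S^3\times S^5$.

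**Corollary 7.2.** *Let $M$ be a simply connected compact complex manifold of complex dimension $1$, $2$ or $3$. Then some $M\times T^{2N}$ is complex affine if and only if $M$ is diffeomorphic to $S^3\times S^3$.*

*Proof.* Use Theorem 7.1 and the list above. A $2$-connected closed $6$-manifold is determined up to diffeomorphism by $b_3$ [Wa]. $\square$

**Corollary 7.3.** *The second half of the Question has a negative answer in every positive dimension. The answer remains negative for $2$-connected parallelizable manifolds.*

*Proof.* The manifold $(\mathbb P^1)^k$ is stably parallelizable and simply connected, but it is not $2$-connected.

The group $SU(3)$ is parallelizable and $2$-connected, and it carries Samelson's complex structure. It satisfies $b_3=1$ and $\pi_4=0$, whereas $\pi_4(S^3\times S^5)=\mathbb Z/2$. So it is not homotopy equivalent to a generalized link of dimension $8$. $\square$

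**Remark 7.4.** The obstruction is specific to complex structures. Indeed, $S^2\times S^1=(\mathbb R^3\setminus\{0\})/2^{\mathbb Z}$ is a real affine manifold.

## 8. Further consequences

**Corollary 8.1.** *Let $X$ be an aspherical compact complex affine manifold with virtually nilpotent holonomy. Then a finite cover of $X$ is diffeomorphic to a nilmanifold, and it carries a complete affine structure compatible with its complex structure.*

*Proof.* The manifold $Y$ is closed and contractible, so it is a point and $L$ has no vertex. The reduced structure therefore has $\Omega=\mathbb C^n$. $\square$

**Corollary 8.2.** *Let $X$ be a compact complex affine manifold whose fundamental group is virtually nilpotent of Hirsch length at most $3$. Then $\tilde X$ has the homotopy type of a point, of a product of at most three odd spheres, or of a connected sum of products of two spheres.*

*Proof.* By Theorem 6.1(ii), we have $m\leq3$. A triangulated $(d-1)$-sphere with at most $d+3$ vertices is polytopal [Ma]. So, unless it is contractible, $U(L)$ has the homotopy type of a link defined by at most two quadrics. These are described in [LdM] and [B-M, Examples 0.4 and 0.5]. $\square$

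Finally, consider *flat complex projective structures*, given by atlases with values in $\mathbb P^n$ and changes of charts in $PGL_{n+1}(\mathbb C)$.

**Theorem 8.3.** *Let $X$ be a compact manifold with a flat complex projective structure whose holonomy is virtually nilpotent. Then $\pi_1(X)$ is virtually nilpotent. In suitable linear coordinates, the developing map is the universal covering of the projectivization of*
$$\Omega_0=(\mathbb C^*)^a\times\mathbb C^b\times U(L)\subset\mathbb C^{n+1}\setminus\{0\},$$
*with $L$ starshaped. If $a>0$, then $\tilde X$ is homotopy equivalent to a generalized link. If $a=0$, it is homotopy equivalent to the quotient of a generalized link by the diagonal circle.*

*Proof.* Put
$$Q=\{(x,v)\in\tilde X\times(\mathbb C^{n+1}\setminus\{0\})\mid [v]=\mathrm{dev}(x)\}.$$
Let $\Pi$ be the group of pairs $(\gamma,g)\in\pi_1(X)\times GL_{n+1}(\mathbb C)$ such that $g$ represents the holonomy of $\gamma$ and $\det g\in2^{\mathbb Z}$. It acts freely and properly on $Q$. The quotient $X'$ is a bundle of elliptic curves over $X$, so it is compact.

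The map $(x,v)\mapsto v$ gives $X'$ an affine structure. Its holonomy is a central extension of that of $X$, so Theorem 6.1 applies. This holonomy contains a nontrivial homothety centred at $0$. Hence the origin chosen in Lemma 1.2 is $0$, and the coordinates of Theorem 6.1 are linear.

The group $\pi_1(X)$ is a quotient of $\pi_1(X')$, so it is virtually nilpotent. Both $\tilde X'\to Q$ and $\tilde X'\to\Omega_0$ are coverings, so $Q\to\Omega_0$ is a covering. It is equivariant under $\mathbb C^*$, and it therefore descends to a covering $\tilde X\to\Omega_0/\mathbb C^*$.

If $a>0$, then $\Omega_0/\mathbb C^*\cong(\mathbb C^*)^{a-1}\times\mathbb C^b\times U(L)$. If $a=0$, then $\Omega_0/\mathbb C^*$ is simply connected and homotopy equivalent to $U(L)/S^1$. The last assertion follows. $\square$

**Remark 8.4.** Dividing Example 0.4 by the scalars gives a flat projective structure on $\mathbb P^1\times T^4$. By Corollary 7.2, this smooth manifold has no complex affine structure.

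Two points are left open by Theorem 7.1.

**Question.** *Is $Y$ diffeomorphic to a generalized link when there are twisted blocks?*

**Question.** *Let $\Sigma$ be a closed Riemann surface of genus at least two. Is some $\Sigma\times T^{2N}$ complex affine?*

By Theorem 6.1, the holonomy of such a structure could not be virtually nilpotent.
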